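\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\AAA}{\mathbb{A}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\git}{/\!\!/}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rems}[thm]{Remarks}

\begin{document}

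\title{Rigid Triples for $E_7(p)$ and $E_8(p)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the simple groups $E_7(p)$, for all primes $p$, and $E_8(p)$, for all odd primes $p$, are Galois groups of regular extensions of $\QQ(s)$, and hence Galois groups over $\QQ$. For $E_8$ we prove, without character theory, that the triple of Guralnick and Malle remains rigid in the bad characteristics $3$ and $5$. For $E_7$ we construct a seven-parameter family of rigid triples of hypergeometric type, and find a member whose reductions modulo $p$ have field of constants $\QQ$.
\end{abstract}

\maketitle

\section{Introduction}

It is not known whether every finite simple group is a Galois group over $\QQ$. Three series of exceptional groups of Lie type have been realized for all good primes $p$. For $G_2(p)$ this is due to Feit--Fong \cite{FF} and Thompson \cite{Th}. For $E_8(p)$, $p\ge7$, it is due to Guralnick and Malle \cite{GM}, after Yun \cite{Yu} had dealt with large $p$. For $F_4(p)$ it is due to Guralnick, L\"ubeck and Yu \cite{GLY}. Yun also constructed motives of type $E_7$ over $\QQ(i)$, but we know of no realization over $\QQ$ of any simple group $E_7(p)$. The method of \cite{GM} does not apply to these groups, since for odd $p$ their regular unipotent classes are not rational.

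Table~\ref{tab} lists the class triples used here. Involutions are named by their centralizers and unipotent classes by their Bala--Carter labels. For $C_3$ we give the order and the centralizer of the semisimple part in the adjoint group. The middle column refers to characteristic~$0$; that triple will be reduced modulo $p$.

\begin{table}[htbp]
\caption{The classes}\label{tab}
\[\begin{array}{|r|ccc|}
\hline
 & E_8(p),\ p\ne2& E_7(p),\ p\ne3& E_7(3)\\
\hline
C_1& \text{involution } D_8& \text{unipotent } A_1& \text{involution } A_7\\
C_2& \text{unipotent } 4A_1& \text{unipotent } A_4+A_2& \text{unipotent } 4A_1\\
C_3& \text{regular unipotent}& \text{regular; } 9,\ A_4T_3& \text{regular; } 4,\ E_6T_1\\
\hline
\end{array}\]
\end{table}

We prove the following.

\begin{thm}\label{main}
The simple groups $E_7(p)$, for every prime $p$, and $E_8(p)$, for every odd prime $p$, are Galois groups of regular extensions of $\QQ(s)$. In particular they occur infinitely often as Galois groups over $\QQ$.
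\end{thm}

For $E_8$ this comes from extending the main theorem of \cite{GM} to $p=3,5$.

\begin{thm}\label{e8}
Let $p$ be odd, $G=E_8(\overline\FF_p)$, and $C_i$ as in Table~\ref{tab}. The triples in $C_1\times C_2\times C_3$ with product $1$ form one regular $G$-orbit, and each of them generates a conjugate of $E_8(p)$.
\end{thm}

For $E_7$ we start in characteristic $0$.

\begin{thm}\label{e7}
Let $G=E_7(\CC)$ be simply connected. Let $C_1$ and $C_2$ be the unipotent classes $A_1$ and $A_4+A_2$, and let $C_3$ be any regular class without eigenvalue $1$ on the $56$-dimensional module. The triples in $C_1\times C_2\times C_3$ with product $1$ form one $G$-orbit, and each of them generates a Zariski dense subgroup.
\end{thm}

Theorem~\ref{main} does not follow formally from this. For odd $p$, rigidity in the algebraic group only gives a Galois group contained in $E_7(p).2$, with a field of constants of degree at most $2$. We show in Section~\ref{sec:const} that this field is $\QQ$ for a suitable $C_3$ and all $p\ge5$, by comparing the $p$-adic representation with the $3$-adic one.

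\begin{rems}
(a) We do not settle $E_8(2)$; see Section~\ref{sec:rem}.

(b) The use of the big Bruhat cell in Section~\ref{sec:E8} builds on \cite{CCC,Co}. Rigid triples in exceptional groups with a regular semisimple class go back to Malle \cite{Ma}. The triples of Theorem~\ref{e7} are analogues of hypergeometric monodromy, with a root element in place of a pseudo-reflection. Their choice was suggested by the pole order counts for Hitchin systems in the physics literature, as in \cite{CDTZ}.

(c) The use of companions for rigid local systems is due to Esnault--Groechenig \cite{EG} and Klevdal--Patrikis \cite{KP}, and the study of Galois actions on pro-$\ell$ fundamental groups to Ihara \cite{Ih}. Zywina \cite{Zy} overcomes a similar quadratic obstruction for $\mathrm{L}_2(p)$ by other means.

(d) The generation statements rely on classifications of maximal subgroups, including the preprint \cite{Cr}. We use no computer calculations of our own.
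\end{rems}

Section~\ref{sec:E8} deals with $E_8$. Sections~\ref{sec:gen}--\ref{sec:const} deal with $E_7(p)$ for $p\ne3$, and Section~\ref{sec:three} with $E_7(3)$.

\section{Preliminaries}\label{sec:prelim}

We number simple roots as in Bourbaki, and write $\theta$ for the highest root, $W$ for the Weyl group and $\chi:G\to T/W$ for the adjoint quotient. A subgroup is \emph{$G$-irreducible} if it lies in no proper parabolic subgroup. By Borel--Tits it then normalizes no nontrivial connected unipotent subgroup. If $\langle x,y\rangle$ is $G$-irreducible, the orbit of $(x,y)$ is closed \cite{BMR}. For a module $E$ of $\Gamma=\langle x,y\rangle$, Scott's inequality \cite{Sc} says
\[\rk(x-1)+\rk(y-1)+\rk(xy-1)\ge 2\dim E-\dim E^\Gamma-\dim (E^*)^\Gamma.\]

Let $\cU=\mathbb P^1_\QQ\setminus\{0,1,\infty\}$, with base point $1/2$. Then $\pi_1(\cU)=\Pi\rtimes\Gal_\QQ$, where $\Pi$ is the free profinite group on loops $\gamma_0,\gamma_1$ around $0,1$. An element $\sigma\in\Gal_\QQ$ sends each of $\gamma_0,\gamma_1,\gamma_0\gamma_1$ to a conjugate of its $\kappa(\sigma)$-th power, where $\kappa$ is the cyclotomic character. Complex conjugation inverts $\gamma_0$ and $\gamma_1$. We use the rigidity criterion (see \cite[Ch.~I]{MM}) in the following form, which is immediate from the uniqueness of $g(\sigma)$.

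\begin{lem}\label{descent}
Let $G$ be simple over $K=\overline\FF_p$ or $\overline\QQ_p$, and let $\rho:\Pi\to G(K)$ be continuous, its image having centralizer $Z(G)$. Suppose that for each $\sigma\in\Gal_\QQ$ we have $\rho\circ\sigma=g(\sigma)\rho\, g(\sigma)^{-1}$ with $g(\sigma)\in G_\ad(K)$. Then $\rho$ and $g$ define a continuous homomorphism $\pi_1(\cU)\to G_\ad(K)$ whose image normalizes that of $\Pi$.
\end{lem}

We need two results on subgroups of $E_7$.

\begin{thm}[Liebeck--Seitz \cite{LS04}]\label{ls}
A maximal closed subgroup of positive dimension of the adjoint group $E_7$, in characteristic $p\ge0$, is one of:
\begin{enumerate}[\rm(a)]
\item a parabolic subgroup;
\item $A_1D_6$, $A_7.2$, $A_2A_5.2$, $A_1^3D_4.S_3$, $A_1^7.\mathrm L_3(2)$, $E_6T_1.2$ or $N(T)$;
\item $A_1F_4$, $G_2C_3$, or, for $p\ne2$, $A_1G_2$ or $(2^2\times D_4).S_3$;
\item for $p\ne2,3$, a group with identity component $A_1$, $A_2$ or $A_1A_1$.
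\end{enumerate}
Those in {\rm(c)} and {\rm(d)} are not of maximal rank.
\end{thm}

We use the standard restrictions of the $56$-dimensional module $V$ to these subgroups freely.

\begin{thm}[Craven {\cite[Thm.~1.1]{Cr}}; Ballantyne--Bates--Rowley \cite{BBR} for $p=2$]\label{craven}
A maximal subgroup, not containing $E_7(p)$, of an almost simple group with socle $E_7(p)$ either lies in a proper closed subgroup of positive dimension, or $p$ is odd and it is almost simple with socle among
\[M_{12},\ M_{22},\ HS,\ Ru,\ \mathrm U_3(3),\ \mathrm U_3(8),\ \mathrm L_2(r)\quad(r=7,8,9,13,19,27,29,37).\]
\end{thm}

\section{Rigidity for $E_8$}\label{sec:E8}

In this section $G$ is adjoint of type $E_7$ or $E_8$ over $\overline\FF_p$, with $p$ odd. Let $B=TU$ be a Borel subgroup, and let $n\in N_G(T)$ represent $w_0=-1$. Then $n$ is an involution with centralizer of type $A_7$ or $D_8$, and its class $C_1$ has dimension $\dim B$. Let $C_2$ be the class $4A_1$. It also has dimension $\dim B$, and its elements have connected centralizers \cite[Tables 22.1.1--2]{LS12}.

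Each element of $Bw_0B$ is $U$-conjugate to exactly one element of $nTU$, and $h\in T$ conjugates $ntU$ to $nth^{-2}U$. So the stabilizer in $B$ of an element of $nTU$ lies in the $2$-torsion subgroup $T[2]$. Thus all $B$-orbits in $Bw_0B$ have dimension $\dim B$, and $C_i\cap Bw_0B$ is empty or a single $B$-orbit.

\begin{lem}\label{model}
The set $C_2\cap Bw_0B$ is nonempty, and $B$ acts on it with trivial stabilizers.
\end{lem}

\begin{proof}
Take $y=\prod_{i=1}^4x_{\beta_i}(1)\in C_2$ with orthogonal roots $\beta_i$. Let $P=QL$ be the parabolic subgroup defined by $\nu=\sum\beta_i^\vee$. The roots of $Q$ have degree $1$, $2$ or $3$, and those of degree $2$ and $3$ give an $L$-module $Q_2\oplus Q_3\le Q$. Here $E=Q_3$ has dimension $6$ for $E_7$ and $8$ for $E_8$, and $[L,L]$ acts on it as $\SL(E)$. As an $\SL(E)$-module, $Q_2$ is the space of alternating forms on $E$, plus a trivial summand for $E_7$.

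We have $y\in Q_2$ and $\dim G/P+\dim(Q_2\oplus Q_3)=\dim B$. Hence $\dim C_P(y)\ge\dim C_G(y)$. So $C_P(y)=C_G(y)$, and $y^P$ is dense in $Q_2\oplus Q_3$. The group $C_L(y)$ is a quotient of $C_P(y)$, hence connected, and by dimension it is $\Sp(E)$.

As $C_2=G\times_Py^P$, the generic stabilizer of $B$ on $C_2$ is the generic stabilizer of a Borel subgroup of $L$ on $Q_2\oplus Q_3$. It is therefore the subgroup of $\Sp(E)$ fixing a generic full flag and a generic vector. The flag splits $E$ into orthogonal hyperbolic planes with a line in each, and the vector has a component off that line in each plane. So this subgroup is trivial.

In particular $C_2$ is spherical. By \cite[Thm.~4.1]{Co}, a spherical class meeting $BwB$ densely has dimension $\ell(w)+\rk(1-w)$. This forces $w=w_0$.
\end{proof}

Thus for each $t\in T$ the set $C_2\cap ntU$ is a single $T[2]$-orbit.

\begin{prop}\label{cell}
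Let $t\in T$, let $y=ntu\in C_2$ with $u\in U$, and put $\Gamma=\langle n,y\rangle$.
\begin{enumerate}[\rm(a)]
\item All simple root coordinates of $u$ are nonzero.
\item Suppose that $tu$ is regular with $C_G(tu)\le B$, and that $\Gamma$ is $G$-irreducible. Then $C_G(\Gamma)=1$, and every $(x',y')\in C_1\times\overline{C_2}$ with $\chi(x'y')=\chi(t)$ is conjugate to $(n,y)$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Suppose the coordinate of $\alpha$ vanishes, so that $u$ lies in the unipotent radical $U'$ of the minimal parabolic subgroup belonging to $\alpha$. The involution $nt$ normalizes the root subgroup $\SL_2$ of $\alpha$ and centralizes a one-dimensional torus in it. This torus acts on the finite set $C_2\cap ntU'$, so it fixes $y$. It contains $\alpha^\vee(-1)\in B\setminus\{1\}$, contradicting Lemma~\ref{model}.

(b) We have $C_G(\Gamma)\le C_B(y)=1$. For any $t'\in T$, the remarks above show:

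\smallskip
$(*)$ the pairs $(x',y')\in C_1\times\overline{C_2}$ with $x'\in Bw_0B$ and $x'y'\in t'U$ form a single $B$-orbit.
\smallskip

Next, $B$ has finitely many orbits on $C_1$ and on $\overline{C_2}$ \cite{Kn}. The projection $BwB\to\dot wT$ maps each orbit onto a coset of the subtorus $(1-w)T$. If $x'\in C_1\cap BwB$ then $w^2=1$, so this subtorus is proper unless $w=w_0$. Hence for generic $t'$ the condition $x'\in Bw_0B$ in $(*)$ is automatic. So the morphism
\[\Phi:(C_1\times\overline{C_2})\git G\longrightarrow T/W,\qquad (x',y')\mapsto\chi(x'y'),\]
is generically bijective.

Let $F\subseteq C_1\times\overline{C_2}$ be the set of pairs over $\chi(t)$. Those with regular product form an open subset, and their products are conjugate to $tu$. So by $(*)$ the orbit of $(n,y)$ is open in $F$. It is also closed, and thus it gives an isolated point of a fibre of $\Phi$.

The source of $\Phi$ is irreducible and the target is normal. Normalize the source, and normalize the target in the (purely inseparable) function field extension. By Zariski's main theorem the resulting birational morphism is an open immersion near an isolated point of a fibre. By separatedness that point is the whole fibre. So $F$ contains only one closed orbit. As this orbit is open in $F$, it is all of $F$.
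\end{proof}

\begin{cor}\label{galois}
In the situation of Proposition~\ref{cell}{\rm(b)}, suppose that $t$ is conjugate to all generators of $\langle t\rangle$. Then $\Gamma$ is conjugate to a subgroup of $G(\FF_p)$. If it is conjugate to $G(\FF_p)$, then it is the group of a regular Galois extension of $\QQ(s)$ ramified only at $0,1,\infty$, with inertia groups generated by $n$, $y$, $tu$.
\end{cor}

\begin{proof}
The orbit $F$ is defined over $\FF_p$, so it has a rational point by Lang's theorem. Define $\rho$ by $\gamma_0\mapsto n$, $\gamma_1\mapsto y$. Each $\rho\circ\sigma$ again gives a pair in $F$. Now apply Lemma~\ref{descent}, noting that $G(\FF_p)$ is self-normalizing.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{e8}, and of Theorem~\ref{main} for $E_8$]
Take $t=1$. By Proposition~\ref{cell}(a), $ny=u$ is regular unipotent, so $B$ is the only Borel subgroup containing it. A parabolic subgroup containing $\Gamma$ therefore contains $B$ and $n$, and equals $G$. So Proposition~\ref{cell}(b) gives the single regular orbit, and we may assume $\Gamma\le E_8(p)$.

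For $p\ge7$ equality holds by \cite[Thm.~1.1]{GM}. Let $p=3$ or $5$, so that $u$ has order $81$ or $125$. By \cite[Thm.~A]{SS}, the maximal subgroups of positive dimension containing $u$ are parabolic. (The subgroup $F_4$ found later for $p=3$ in \cite{CST} has no element of order $81$.) By \cite[Thm.~3.4]{GM}, a finite subgroup of $E_8$ which contains a regular unipotent element, and lies in no proper closed subgroup of positive dimension, contains a conjugate of $E_8(p)$ unless $p\in\{2,7\}$ or $p\ge31$. So $\Gamma=E_8(p)$, and Corollary~\ref{galois} applies.
\end{proof}

\section{Subgroups of $E_7$ Containing Root Elements}\label{sec:gen}

In Sections~\ref{sec:gen}--\ref{sec:const}, $G$ is simply connected of type $E_7$, with centre $\{\pm1\}$ and $56$-dimensional module $V$. In this section the ground field is algebraically closed of any characteristic $p\ge0$.

Let $\lambda=\omega_4^\vee$, a coweight of squared length $12$. Let $P=U_PL$ be the parabolic subgroup it defines; $L$ has type $A_1A_2A_3T_1$. Let $X_1$ consist of $1$ and the root elements, and let $X_2$ be the union of the conjugates of $U_P$. These are closed irreducible varieties of dimensions $34$ and $106$. In characteristic $0$ they are the closures of the classes $A_1$ and $A_4+A_2$.

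A root element $x$ satisfies $(x-1)^2=0$ and $\rk(x-1)=12$ on $V$. If $y\in U_P$, then $y-1$ raises the $\lambda$-filtration of any module. So the fixed space of $y$ is at least as large as each $\lambda$-weight space. On $V$ the weights $-3,\dots,3$ have multiplicities $4,6,12,12,12,6,4$. Hence
\begin{equation}\label{eq:y}
\dim V^y\ge12\quad\text{and}\quad (y-1)^7V=0\qquad\text{for }y\in X_2.
\end{equation}

\begin{prop}\label{sat}
Let $(x,y)\in X_1\times X_2$, and suppose that $xy$ has no eigenvalue $1$ on $V$. Put $\Gamma=\langle x,y\rangle$. Then the root subgroups containing the $\Gamma$-conjugates of $x$ generate $G$. Consequently $\langle x^\Gamma\rangle$ is irreducible on $V$, and also on $\Lie(G)$ if $p\ne2$.
\end{prop}

\begin{proof}
The consequence holds because a root subgroup acts by polynomials in any one of its nontrivial elements, on $V$ and, for $p\ne2$, on $\Lie(G)$.

\smallskip\noindent{\bf Step 1.} \emph{$\Gamma$ is $G$-irreducible.}
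Suppose $\Gamma$ lies in a proper parabolic subgroup, and let $x',y'$ be the images in a Levi factor $M$. Any two parabolic subgroups share a maximal torus. Hence $x'$ is trivial or a root element of $M$, and $y'$ lies in the unipotent radical of a parabolic subgroup of $M$ defined by a conjugate $\lambda'$ of $\lambda$. As $x'y'$ is not unipotent, $x'\ne1$.

Let $M_1$ be the simple factor of $M$ containing $x'$, and $y_1$ the component of $y'$ in it. Then $x'y_1$ has the same eigenvalues on $V$ as $xy$. So $V^{M_1}=0$, and $M_1$ is not conjugate into the Levi subgroup $E_6$. This leaves the types $A_5''$, $A_6$ and $D_6$. In each case the natural module $E$ of $M_1$ is a summand of $V$.

The projection of $\lambda'$ to $M_1$ has squared length at most $12$. In type $A$, if the $\lambda'$-weights on $E$ were distinct, it would have squared length at least $2(\frac14+\frac94+\frac{25}4)>12$. The same bound holds in type $D_6$ if all multiplicities are at most $2$. So $\dim E^{y_1}>\rk(x'-1|_E)$. Thus $x'$ and $y_1$ fix a common nonzero vector, a contradiction.

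\smallskip\noindent{\bf Step 2.} \emph{Reduction to three subgroups.}
Let $H$ be the closed connected subgroup generated by the given root subgroups, and suppose $H\ne G$. Then $\Gamma\le H\langle y\rangle\le M$, with $M$ as in Theorem~\ref{ls}(b)--(d). As $y$ is unipotent, the semisimple part $t$ of $xy$ lies in $H$. So $V^H=0$. Moreover $y$ normalizes a Borel subgroup of $C_G(H)^\circ$, which is then normalized by $\Gamma$. By Step 1, $C_G(H)^\circ$ is a torus.

A root subgroup of $G$ lying in $M^\circ$ is a root subgroup of $M^\circ$. Indeed, it generates an $\SL_2$ together with a suitable $M^\circ$-conjugate, and it is the subgroup of $G$ of weight $2$ for the coroot of this $\SL_2$. In particular it is normalized by every maximal torus of $G$ containing that coroot.

So $x$ lies in a simple factor of $M^\circ$. Since $C_G(H)^\circ$ is a torus, $y$ permutes the simple factors of $M^\circ$ transitively. By Theorem~\ref{ls}, $M^\circ$ is then simply laced. Hence all its root subgroups are root subgroups of $G$, and $M$ has maximal rank. This leaves $M^\circ=E_6T_1$, $A_1^7$ or $A_7$.

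\smallskip\noindent{\bf Step 3.} \emph{These do not occur.}
The first is excluded by $V^H=0$. In the second, $V$ is a sum of seven $8$-dimensional modules permuted cyclically by $y$. Then $\dim V^y\le8$, contrary to \eqref{eq:y}.

In the third, $V=\Lambda^2E\oplus\Lambda^2E^*$ with $\dim E=8$, and $x$ is a transvection on $E$. Suppose $y\in M^\circ$. By Step 1 it has a single Jordan block on $E$, with a cyclic vector $v$. A $y$-invariant alternating form on $E$ is determined by its values on $(v,y^iv)$ for $1\le i\le4$. The same applies to $E^*$, so again $\dim V^y\le8$.

Finally suppose $y\notin M^\circ$. Then $p=2$, and the unipotent part of $xy$ lies outside $M^\circ$ and centralizes $t$. So the eigenvalues of $t$ on $E$ are closed under inversion, and $t$ has the eigenvalue $1$ on $\Lambda^2E$. This is a contradiction.
\end{proof}

\begin{prop}\label{gen}
In Proposition~\ref{sat}, let the field be $\overline\FF_p$ with $p\ne3$. Suppose that all traces of $\Gamma$ on $V$ lie in $\FF_p$, and that $\Gamma$ has an element of order $9$. Then $\Gamma$ is conjugate to $G(\FF_p)$.
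\end{prop}

\begin{proof}
By irreducibility, $(x,y)$ is conjugate to its Frobenius image by an element of $\GL(V)$. By Proposition~\ref{sat} this element normalizes $G$, so it lies in $G$ up to a scalar. By Lang's theorem we may assume $\Gamma\le G(\FF_p)$. Suppose the inclusion is proper, and apply Theorem~\ref{craven}.

Let $p\ge5$. As $\Gamma$ is irreducible on $\Lie(G)$, it lies in no proper closed subgroup of positive dimension. By the Baer--Suzuki theorem, two conjugates of $x$ generate a group that is not a $p$-group. This group is $\SL_2(p)$, and it embeds in $E_7(p)$. So the socle in Theorem~\ref{craven} has an involution with nonsolvable centralizer, and is $M_{12}$, $HS$ or $Ru$. None of these has an automorphism of order $9$.

Let $p=2$. Then $\Gamma\le M$ with $M$ as in Theorem~\ref{ls} and irreducible on $V$. So $M$ is $A_7.2$, $A_1^7.\mathrm L_3(2)$ or $N(T)$. In the first two cases, an element that does not stabilize each $M^\circ$-summand of $V$ has $\rk(g-1)\ge16$. So $\langle x^\Gamma\rangle$ stabilizes them all, which is impossible. In the last case, \eqref{eq:y} shows that the orbits of $y$ on the weights of $V$ have length at most $4$. So $y^4=1$ and $\dim V^y\ge14$. Then $V^x\cap V^y\ne0$, a contradiction.
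\end{proof}

\section{Characteristic Zero}\label{sec:zero}

We now work over $\CC$. Identify $X_1$ with the closure $\cO$ of the minimal nilpotent orbit in $\fg=\Lie(G)$, via $\exp$. Let $\mu:\cO\to\fl=\Lie(L)$ be the orthogonal projection.

\begin{lem}\label{inv}
The map $\mu$ is dominant and induces an isomorphism $\CC[\fl]^L\cong\CC[\cO]^L$. So $\CC[\cO]^L$ is a polynomial ring with generators of degrees $1,2,2,2,3,3,4$.
\end{lem}

\begin{proof}
Let $\alpha=\alpha_2$, and let $\fg_1$ be the $32$-dimensional weight $1$ space of $\alpha^\vee$. The subgroup $D_6$ orthogonal to $\alpha$ contains $\SL(E)$ and $\SL(E')$, with $\dim E=\dim E'=4$ and simple roots $\{-\theta,\alpha_1,\alpha_3\}$ and $\{\alpha_5,\alpha_6,\alpha_7\}$. As a module for these, $\fg_1$ is the space of pairs $v=(A,A')$ of linear maps $A:E\to E'$ and $A':E'\to E$. The group $L$ is the product of $\SL_2(\alpha)$, $\SL(E')$ and a Levi subgroup $\GL_3\le\SL(E)$.

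Put $\phi(v)=\exp(\ad\,v)e_{-\alpha}\in\cO$. The translates of $\phi(\fg_1)$ under $\SL_2(\alpha)$ contain the open Bruhat cell of $\cO$. So $\phi^*$ embeds $\CC[\cO]^L$ into $R=\CC[\fg_1]^{\GL_3\times\SL(E')}$.

Let $a=\det A$, $a'=\det A'$ and $m=\frac14\tr A'A$. Let $p_2,p_3,p_4$ be the elementary symmetric functions of the eigenvalues of $A'A-m$, and $q_1,q_2,q_3$ those of its $3\times3$ block. By classical invariant theory $R=\CC[m,p_2,p_3,q_1,q_2,q_3,a,a']$ is a polynomial ring, and
\begin{equation}\label{eq:det}
aa'=m^4+p_2m^2+p_3m+p_4.
\end{equation}

The components of $\phi(v)$ in $\mathfrak{sl}(E)$ and $\mathfrak{sl}(E')$ are given by the moment map of the symplectic module $\fg_1$. So they are nonzero multiples of $A'A-m$ and $AA'-m$. There is no $D_6$-invariant quadratic form on $\fg_1$, so the component in $\mathfrak{sl}_2(\alpha)$ is $e_{-\alpha}+I(v)e_\alpha$ with $I$ an invariant quartic. Thus
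\begin{equation}\label{eq:I}
I=c_1a+c_2a'+c_3m^2+c_4p_2
\end{equation}
for constants $c_i$. The vector $v=(1,0)$ is a sum of root vectors for four orthogonal roots with sum $2\alpha$. Hence $(\ad\,v)^4e_{-\alpha}\ne0$, and $c_1\ne0$. Likewise $c_2\ne0$.

The image of $\CC[\fl]^L$ in $R$ is $R_0=\CC[p_2,p_3,p_4,q_1,q_2,q_3,I]$. The fibres of the corresponding map $\AAA^8\to\AAA^7$ are the curves \eqref{eq:det}, \eqref{eq:I} in the variables $m,a,a'$. They are all nonempty. They can be written as
\[(c_1a-c_2a')^2=(I-c_3m^2-c_4p_2)^2-4c_1c_2(m^4+p_2m^2+p_3m+p_4).\]
The right side is nonconstant in $m$ if $p_3\ne0$, and is then squarefree for generic $p_4$. So the generic fibre is irreducible. It follows that the seven generators of $R_0$ are algebraically independent and that $R_0$ is algebraically closed in $R$.

In particular $\mu$ is dominant. It is a moment map, so $L$ has finite generic stabilizers on $\cO$. Hence $\CC[\cO]^L$ has transcendence degree at most $34-27=7$. It is therefore algebraic over $R_0$, and equals $R_0$.
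\end{proof}

\begin{thm}\label{iso}
The map $(x,y)\mapsto\chi(xy)$ induces an isomorphism, defined over $\QQ$,
\[\Phi:(X_1\times X_2)\git G\longrightarrow T/W\cong\AAA^7.\]
\end{thm}

\begin{proof}
For $e\in\cO$ near $0$, write $\exp(e)=u^-l(e)u^+$ in $U_P^-LU_P$. The first order term of $e\mapsto l(e)$ is $\mu$, so this map is dominant onto $L$. Now $y=(u^-)^{-1}$ lies in $X_2$, since $-1\in W$, and $\chi(\exp(e)y)=\chi(l(e))$. So $\Phi$ is dominant.

Filter $\CC[\cO\times X_2]^G$ by the degree in $e$. Let $h$ span the centre of $\fl$. Then $h+\Lie(U_P)$ lies in the orbit $G\cdot h\cong G/L$, so $\log X_2$ lies in its asymptotic cone. Thus, as a $G$-module, $\CC[X_2]$ is a quotient of $\CC[G/L]$. By Frobenius reciprocity
\[\dim\CC[\cO\times X_2]^G_{\le d}\le\dim\CC[\cO]^L_{\le d}.\]

The fundamental character $\chi_i(\exp(e)y)$ has degree at most $\langle\omega_i,\theta^\vee\rangle$ in $e$. These seven numbers are $2,2,3,4,3,2,1$, which are exactly the degrees in Lemma~\ref{inv}. The $\chi_i(xy)$ are algebraically independent. So their monomials of weighted degree at most $d$ span a space of dimension $\dim\CC[\cO]^L_{\le d}$. Hence they span $\CC[\cO\times X_2]^G_{\le d}$, for every $d$.
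\end{proof}

\begin{proof}[Proof of Theorem~\ref{e7}]
Consider the pairs in $X_1\times X_2$ whose product has a given semisimple part without eigenvalue $1$. By Proposition~\ref{sat} each generates a Zariski dense subgroup, and so has closed orbit. By Theorem~\ref{iso} they form exactly one orbit. Scott's inequality on $\fg$ shows that the dimensions of the classes of $x$, $y$, $xy$ add up to at least $266=34+106+126$. So $x\in C_1$, $y\in C_2$, and $xy$ is regular.
\end{proof}

Since equality holds in Scott's inequality, these triples are also cohomologically rigid.

\section{The Field of Constants}\label{sec:const}

Regard $T$ as the diagonal torus of $\SL(E)/\{\pm1\}\le G$, where $\dim E=8$ and $V=\Lambda^2E\oplus\Lambda^2E^*$. Put
\[\Pf(t)=-\det(1-t\mid\Lambda^2E),\qquad\text{so that}\quad\Pf(t)^2=\det(1-t\mid V).\]
Then $W$ acts on $\Pf$ by a sign. The reflections are all conjugate and those in $S_8$ fix $\Pf$, so $\Pf\in\ZZ[T]^W$. We view it as a class function on $G$. It is irreducible in $\CC[T]^W$, because its divisor in $T$ consists of $28$ subtori of multiplicity one, permuted transitively. Note that $\Pf(-1)=-2^{28}$.

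Let $G'$ be an inner form of $G$ over a field $K$ of characteristic not $2$. Let $\delta:G'_\ad(K)\to K^\times/K^{\times2}$ be the connecting homomorphism, whose kernel is the image of $G'(K)$. For $g\in G'_\ad(K)$ with lift $\hat g\in G'(\overline K)$, put $\tau(g)=\tr(\hat g\mid V)^2\in K$. Since $-1$ changes the sign of the trace,
\begin{equation}\label{eq:tau}
\tau(g)\text{ represents }\delta(g)\text{ whenever }\tau(g)\ne0.
\end{equation}

Let $X^\circ\subset X_1\times X_2$ be defined by $\Pf(xy)\ne0$. By Section~\ref{sec:zero} and Luna's slice theorem, $X^\circ$ is a principal $G_\ad$-bundle over $\{\Pf\ne0\}\subset\AAA^7$. As $-1\in W$, the pairs $(x,y)$ and $(x^{-1},y^{-1})$ lie in the same fibre. So there is a unique $c=c(x,y)\in G_\ad$ inverting both $x$ and $y$, and it depends regularly on $(x,y)$.

\begin{prop}\label{sign}
Let $K$ have characteristic $0$, and let $(x,y)\in X^\circ$ be a $K$-rational pair in an inner form $G'$. Then $\delta(c)=\Pf(xy)$ modulo squares.
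\end{prop}

\begin{proof}
For a word $\gamma$ in $x,y$, the function $f_\gamma=\tau(c\gamma)$ is regular and invariant on $X^\circ$. So it lies in $\QQ[\AAA^7][\Pf^{-1}]$. Each product $f_\gamma f_{\gamma'}$ is the square of the function $\tr(\hat c\gamma)\tr(\hat c\gamma')$ in this ring. By Burnside's theorem the $f_\gamma$ have no common zero on $X^\circ$. Hence there are $d\in\QQ^\times$ and $j\in\{0,1\}$ such that every nonzero $f_\gamma$ is $d\Pf^j$ times a square. By \eqref{eq:tau}, $\delta(c)=d\Pf(xy)^j$ for all $K$, $G'$ and $(x,y)$. We evaluate this twice.

First take $G$ split over $\QQ$, and $u=\exp(\sum e_{\alpha_i})$. The pairs with $xy=-u$ form a torsor under the connected unipotent group $C_{G_\ad}(u)$, so there is a rational one. The element $xc$ inverts $xy$, so it lies in $\rho^\vee(-1)C_{G_\ad}(u)$, where $\rho^\vee$ is half the sum of the positive coroots. As $\rho^\vee$ is not in the coroot lattice, $\delta(c)=-1$. Thus $d(-1)^j=-1$ modulo squares.

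Next take the real form $G'=E_{7(-5)}$, whose Satake diagram has black nodes $2,5,7$. The maximal parabolic subgroups for the nodes $1$ and $4$ are defined over $\RR$. So the real points of $X_1\times X_2$ are Zariski dense, and there is a real pair in $X^\circ$. The group $G'_\ad(\RR)$ is generated by its identity component and the real points of a maximal split torus. The cocharacter lattice of this torus has basis $\omega_1^\vee,\omega_3^\vee,\omega_4^\vee,\omega_6^\vee$, and so lies in the coroot lattice. Hence $\delta$ is trivial on $G'_\ad(\RR)$, and $d\Pf(xy)^j>0$ for this pair.

This excludes $j=0$. So $j=1$ and $d$ is a square.
\end{proof}

Now let $\zeta$ be a primitive ninth root of unity, and put
\[t=\operatorname{diag}(\zeta^3,\zeta^3,\zeta^3,\zeta^3,\zeta^3,\zeta,\zeta^4,\zeta^7)\in T.\]
This is conjugate to $t^4$ by a permutation, and to $t^{-1}$ by $-1\in W$. So its class is rational. Moreover
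\[\Pf(t)=-(1-\zeta^6)^{11}(1-\zeta^3)^5=3^8.\]
The fibre of $X^\circ$ over $\chi(t)$ is a $G_\ad$-torsor over $\QQ$. Twisting by it gives an inner form $G'$ over $\QQ$ and a pair $x,y\in G'(\QQ)$ with $\chi(xy)=\chi(t)$. Fix these, and let $\Gamma=\langle x,y\rangle$.

By \cite[Thm.~1.2]{KP}, a $G$-irreducible, cohomologically rigid local system with quasi-unipotent local monodromy, for $G$ semisimple, is conjugate into $G(\overline\ZZ)$. This applies to every pair in $X^\circ$ whose product has semisimple part of finite order. In particular the closure $\Gamma_r$ of $\Gamma$ in $G'(\QQ_r)$ is compact for every prime $r$. We get $\rho_r:\Pi\to\Gamma_r$ with $\gamma_0\mapsto x$ and $\gamma_1\mapsto y$.

Since the class of $t$ is rational, each $\rho_r\circ\sigma$ gives a pair in the same fibre. So Lemma~\ref{descent} gives $g_r:\Gal_\QQ\to G'_\ad(\QQ_r)$, the values being rational by uniqueness. Put
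\[\delta_r=\delta\circ g_r:\Gal_\QQ\longrightarrow\QQ_r^\times/\QQ_r^{\times2}.\]

\begin{lem}\label{good}
Let $r\ne3$. In an integral model of $\Gamma$, the reduction modulo $r$ is conjugate to $G(\FF_r)$, and each $g_r(\sigma)$ is integral. For each $\sigma$ there is $\gamma\in\Gamma$ such that $\tau(g_r(\sigma)\gamma)$ is a unit. In particular $\delta_r(\sigma)$ has even valuation.
\end{lem}

\begin{proof}
The varieties $X_i$ are images of proper morphisms over $\ZZ$, such as $G\times_PU_P\to G$. So the reduced pair lies in $X_1\times X_2$. Its product has no eigenvalue $1$, since $\Pf(t)=3^8$, and its semisimple part has order $9$. The traces of $\Gamma$ are rational integers. So Proposition~\ref{gen} applies.

By Burnside's theorem and Nakayama's lemma, $\Gamma$ spans the full endomorphism ring of the lattice $V_{\overline\ZZ_r}$. A lift of $g_r(\sigma)$ normalizes this ring and has determinant $1$, so it is an automorphism of the lattice. Its product with some $\gamma\in\Gamma$ then has unit trace.
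\end{proof}

\begin{lem}\label{pro3}
The character $\delta_3$ is trivial.
\end{lem}

\begin{proof}
Let $f$ be a coefficient of the characteristic polynomial on $V$ of a word in two letters. By Theorem~\ref{iso}, $f$ defines an element of $\QQ[T]^W$. By integrality, $f\cdot\Pf$ takes algebraic integer values at all torsion points of $T$. Averaging against characters over $T[N]$, for two large primes $N$, gives $f\cdot\Pf\in\ZZ[T]$. By Gauss's lemma, $f\in\ZZ[T]$.

Hence $f(t)\equiv f(1)$ modulo $1-\zeta$. We can compute $f(1)$ on the pair $(1,1)\in X_1\times X_2$. It follows that all elements of $\Gamma$ are unipotent modulo $3$. So $\Gamma_3$ is a pro-$3$ group.

The group $\Gal_{\QQ(\zeta^3)}$ acts trivially on $\Pi^{\rm ab}/3$, hence on the Frattini quotient of $\Gamma_3$. So it acts on $\Gamma_3$ through a pro-$3$ group. As $g_3(\sigma)$ is determined by its action on $\Gamma_3$, the character $\delta_3$ is trivial on this subgroup of index $2$. Finally $g_3$ sends complex conjugation to $c$, and $\delta(c)=3^8$ is a square by Proposition~\ref{sign}.
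\end{proof}

To pass from $3$ to other primes we use the following result of Lafforgue \cite{La} and Drinfeld \cite{Dr}. The statement on local monodromy is due to Deligne, \cite[Thm.~9.8]{De73} and \cite[1.8.4]{De80}. See also \cite[\S6]{KP}.

\begin{thm}\label{comp}
Let $\ell\ne p$, and let $\rho:\pi_1(\cU_{\FF_\ell})\to G(\overline\QQ_p)$ be continuous with Zariski dense image. In every representation of $G$, its Frobenius eigenvalues are algebraic numbers all of whose complex absolute values are $1$.

For every prime $r\ne\ell$ and every field isomorphism $\iota:\overline\QQ_p\to\overline\QQ_r$ there is a continuous $\rho':\pi_1(\cU_{\FF_\ell})\to G(\overline\QQ_r)$ with the following property. In every representation of $G$, the characteristic polynomials of Frobenius of $\rho$ and $\rho'$ correspond under $\iota$. So do the inertia representations of the Weil--Deligne representations at $0,1,\infty$, together with their monodromy operators.
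\end{thm}

\begin{prop}\label{triv}
The character $\delta_p$ is trivial for every $p\ge5$.
\end{prop}

\begin{proof}
Let $\ell\equiv2\pmod3$ be an odd prime not dividing the order of the profinite group $\Gamma_p$. The latter condition excludes finitely many primes. Let $\sigma\in\Gal_\QQ$ be a Frobenius element at $\ell$.

By Grothendieck's specialization theorem, the tame fundamental group of $\cU_{\FF_\ell}$ is a quotient of $\Pi\rtimes D_\ell$, where $D_\ell\ni\sigma$ is a decomposition group. Moreover $\rho_p$ factors through its geometric part. Sending Frobenius to a lift of $g_p(\sigma)$ extends $\rho_p$ to a representation $\rho$ as in Theorem~\ref{comp}.

By Chebotarev's theorem there is a closed point of odd degree $m$ whose Frobenius image has nonzero trace on $V$. Its Frobenius element is the image of $\gamma\sigma^m$ for some $\gamma\in\Pi$. Put
\[a=\tau\bigl(\rho_p(\gamma)g_p(\sigma)^m\bigr)\ne0.\]

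Let $r\ne\ell$, and let $\iota$ and $\rho'$ be as in Theorem~\ref{comp}. Then $\rho'$ is tame, and so it defines a pair $(x',y')$. The elements $x'$ and $y'$ are unipotent with the same Jordan blocks as $x$ and $y$ in every representation. So they lie in $C_1$ and $C_2$. Also $\chi(x'y')=\iota\chi(t)=\chi(t)$. By Theorem~\ref{e7} we may assume that $\rho'$ restricts to $\rho_r$ on $\Pi$. By uniqueness, $\rho'(\sigma)$ lifts $g_r(\sigma)$. Therefore
\[\iota(a)=\tau\bigl(\rho_r(\gamma)g_r(\sigma)^m\bigr).\]

The right side does not depend on $\iota$, so $a\in\QQ$. The Frobenius eigenvalues on $V$ have absolute value $1$ and are closed under inversion, so the trace is real and $a>0$. By \eqref{eq:tau}, $a$ represents $\delta_r(\sigma)$ for all $r\ne\ell$.

By Lemma~\ref{good}, $a$ has even valuation at all $r\ne3,\ell$. So $a$ is a square times $1$, $3$, $\ell$ or $3\ell$. By Lemma~\ref{pro3} it is a square in $\QQ_3$, and $3,\ell,3\ell$ are not. Hence $a$ is a rational square, and $\delta_p(\sigma)=1$.

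By Chebotarev's theorem, $\delta_p$ is trivial on the complement of $\Gal_{\QQ(\zeta^3)}$. This complement generates $\Gal_\QQ$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} for $E_7(p)$, $p\ne3$]
By Lemma~\ref{good}, reducing $\rho_p$ and $g_p$ gives a homomorphism $\pi_1(\cU)\to G_\ad(\overline\FF_p)$ that maps $\Pi$ onto the simple group $E_7(p)$. Its image lies in the normalizer $G_\ad(\FF_p)$. For $p=2$ this equals $E_7(2)$.

Let $p\ge5$ and $\sigma\in\Gal_\QQ$. Choose $\gamma$ such that $\tau(g_p(\sigma)\gamma)$ is a unit. It is a square in $\ZZ_p$ by Proposition~\ref{triv}, hence a nonzero square modulo $p$. By \eqref{eq:tau} over $\FF_p$, the reduction of $g_p(\sigma)\gamma$ lies in $E_7(p)$.

So in all cases $\pi_1(\cU)$ and $\Pi$ have the same image $E_7(p)$. This gives the required regular extension.
\end{proof}

\section{Rigidity for $E_7(3)$}\label{sec:three}

We return to Section~\ref{sec:E8}, with $G$ adjoint of type $E_7$ and $p=3$. Put $\varpi=\omega_7^\vee$ and $t=\varpi(i)$, where $i^2=-1$. Then $t$ has order $4$ and is conjugate to $t^{-1}$, and $C_G(t)$ is the Levi subgroup $E_6T_1$. Let $x=n$, $y=ntu$ and $\Gamma=\langle x,y\rangle$. By Proposition~\ref{cell}(a), $xy$ is $U$-conjugate to $tu_0$ with $u_0$ regular unipotent in $E_6$, of order $27$. So $xy$ is regular and its centralizer lies in $B$. After conjugating by $U$ we may assume $xy=tu_0$.

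In the simply connected group, $x$ lifts to an element with square $-1$. The element $t$ lifts to $\hat t=(2\varpi)(\xi)$, with $\xi^2=i$. The eigenvalues of $\hat t$ on $V$ are $\xi^{\pm1}$, each $27$ times, and $\xi^{\pm3}$. Its trace is therefore $26\sqrt2\notin\FF_3$.

\begin{lem}\label{irr3}
The group $\Gamma$ is $G$-irreducible.
\end{lem}

\begin{proof}
Work in the simply connected group. Suppose a minimal parabolic overgroup of $\Gamma$ is proper. Let $M$ be a standard Levi factor, and $x',y'$ the images in $M$. They generate an $M$-irreducible subgroup. Here $x'$ is conjugate to $x$, and $y'\in\overline{C_2}$. The semisimple part of $x'y'$ is $M$-conjugate to $(2\varpi')(\xi)$ for some $\varpi'\in W\varpi$.

Let $\omega$ be a character of $M$, and $m=\langle\omega,2\varpi'\rangle$. Then $\omega(x')=\xi^m$ and $\omega(x')^2=\omega(-1)=(-1)^m$. So $4\mid m$. In particular $\omega$ lies in the root lattice. Thus $M$ contains the nodes $2,5,7$, and its simple factors have type $A$ or $D$.

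Let $M_1$ be a simple factor, with Borel subgroup $B_1$. As $B$ has finitely many orbits on $\overline{C_2}$, the class of $y'$ in $M_1$ has dimension at most $\dim B_1$. Apply Scott's inequality to $\mathfrak{gl}_j$ in type $A$, or to $\mathfrak{so}_{2j}$ in type $D$. The invariants are the scalars in the first case, and zero in the second since $3$ is a very good prime \cite{BMRT}. It follows that the class of $x'$ in $M_1$ has dimension at least $\dim B_1$. As $x'^2$ is central, $x'$ inverts a maximal torus of $M_1$. So $M_1$ has type $A_1$, $D_4$ or $D_6$.

Hence $-1$ lies in the Weyl group of $[M,M]$. So the orthogonal complement of the roots of $M$ is spanned by roots, and these generate the character group of $M$. For a root we have $|m|\le2$, so $m=0$. Thus $x'\in[M,M]$, and it represents the longest element of the Weyl group. Therefore
\[(2\rho_M^\vee)(-1)=x'^2=-1=(\alpha_2^\vee+\alpha_5^\vee+\alpha_7^\vee)(-1).\]
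Modulo $2$, a factor $A_1$ contributes its coroot to $2\rho_M^\vee$, a factor $D_4$ contributes $0$, and $D_6$ contributes $\alpha_2^\vee+\alpha_3^\vee$. So $M$ has exactly the nodes $2,5,7$. Then $x'$ is conjugate to $(\alpha_2^\vee+\alpha_5^\vee+\alpha_7^\vee)(i)$, hence to $(2\varpi)(i)$. Its centralizer is $E_6T_1$ rather than $A_7$, a contradiction.
\end{proof}

By Proposition~\ref{cell} and Corollary~\ref{galois}, $C_G(\Gamma)=1$, and after conjugation $\Gamma\le G(\FF_3)=E_7(3).2$. The trace of $\hat t$ shows that $t\notin E_7(3)$.

\begin{lem}\label{gen3}
We have $\Gamma=E_7(3).2$.
\end{lem}

\begin{proof}
The cocharacter $\nu$ of Lemma~\ref{model} has weights $0,\pm1,\pm2,\pm3$ on $V$, with multiplicities $12,15,6,1$. As $y-1$ raises weights by at least $2$,
\begin{equation}\label{eq:4A1}
\dim V^y\ge27\quad\text{and}\quad\rk(y-1)^2\le8.
\end{equation}

Suppose $\Gamma$ is proper. None of the simple groups listed in Theorem~\ref{craven} has an automorphism of order $27$. So $\Gamma\le M$ for a reductive $M$ in Theorem~\ref{ls} with an element of order $27$. There are five possibilities.

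\smallskip\noindent{\bf Case 1.} $M=A_1D_6$. This has nontrivial centre, whereas $C_G(\Gamma)=1$.

\smallskip\noindent{\bf Case 2.} $M=E_6T_1.2$. By Lemma~\ref{irr3}, $x\notin M^\circ$, and so $t\notin M^\circ$. Then $\hat t$ permutes the summands $1,27,27,1$ of $V$ without fixing any, and has trace $0$. This is false.

\smallskip\noindent{\bf Case 3.} $M=(2^2\times D_4).S_3$. Then $u_0$ maps to a $3$-cycle in $M/M^\circ\cong S_4$, so $t\in M^\circ$. As $V$ restricts to two copies of the adjoint module of $D_4$, the element $\hat t$ has an eigenvalue $\pm1$. This is false.

\smallskip\noindent{\bf Case 4.} $M=A_1^3D_4.S_3$. Again $u_0$ maps to a $3$-cycle and $t\in M^\circ$. So $x\in M^\circ$, and $y$ maps to a $3$-cycle. It permutes cyclically the three $16$-dimensional summands of $V=8+16+16+16$. Thus $\dim V^y\le24$, contrary to \eqref{eq:4A1}.

\smallskip\noindent{\bf Case 5.} $M=A_1F_4$. Write $x=x_1x_2$ and $y=y_1y_2$ accordingly. By Lemma~\ref{irr3}, $y_1\ne1$. The module $V$ has a composition factor $2\otimes25$. On it, the rank of $(y-1)^2$ is at least the rank of $y_2-1$ on the $25$-dimensional module. So the latter is at most $8$.

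The $F_4$-component of $u_0$ has order $27$, so it is regular in $F_4$. Hence the $F_4$-component of $t$ is trivial, and $x_2y_2$ is unipotent of order $27$. As $y^3=1$, we have $x_2\ne1$. So $x_2$ has a $(-1)$-eigenspace of dimension $12$ or $16$ on the $25$-dimensional module. This meets the fixed space of $y_2$. Then $x_2y_2$ has the eigenvalue $-1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} for $E_7(3)$]
By Corollary~\ref{galois} there is a regular Galois extension of $\QQ(s)$ with group $E_7(3).2$. We pass to the subgroup of index $2$ in the standard way (see \cite[\S4.5]{Se}). The fixed field of $E_7(3)$ is a regular quadratic extension of $\QQ(s)$, ramified exactly at the two rational points $0$ and $\infty$. So it is a rational function field over $\QQ$.
\end{proof}

This completes the regular realizations in Theorem~\ref{main}. The statement over $\QQ$ follows from Hilbert's irreducibility theorem.

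\section{Remarks on $E_8(2)$}\label{sec:rem}

The one group $E_7(p)$ or $E_8(p)$ not covered by Theorem~\ref{main} is $E_8(2)$, and we have not been able to realize it. The hypothesis $p\ne2$ in Theorem~\ref{e8} cannot be dropped. In characteristic $2$, both the element $n$ and the elements of the class $4A_1$ are involutions. So the pairs of Section~\ref{sec:E8} generate dihedral groups, whatever the third class.

The method of Section~\ref{sec:zero} does not carry over either. It would need a Levi subgroup of $E_8$ whose invariant degrees are the coefficients $2,2,3,3,4,4,5,6$ of the highest root. There is none, since a proper Levi subgroup has an invariant of degree $1$.

\end{document}
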